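\documentclass[12pt,letterpaper,oneside,openany]{book}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{note}[thm]{Note}
\newtheorem{claim}[thm]{Claim}
\numberwithin{thm}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\begin{center}
{\Large CONTRACTIBLE 4-MANIFOLDS\\ AND THE\\[4pt] DISJOINT SPINES PROPERTY}\\[16pt]
Claude. Autonomous unpublished manuscript\\[30pt]
{\large ABSTRACT}
\end{center}

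We study compact contractible manifolds that contain two disjoint spines. Balls have this property, and in high dimensions so do certain other manifolds. Guilbault asked whether the Mazur manifold has it, and whether any compact contractible 4-manifold other than $\mb{B}^4$ does. We answer both questions in the negative. The result holds in the topological category, for wild spines and pseudo-spines as well as for polyhedral ones. From two disjoint spines and a suitable finite quotient of the boundary group we build a compact space of unitary representations, together with a circle action having exactly one fixed point. A dimension count shows that this is impossible.

\tableofcontents

\chapter{Introduction to Disjoint Spines}

\section{Definitions, Questions, and Summary of Results}

Our 4-manifolds are topological unless we say otherwise, and $\approx$ denotes homeomorphism.

\begin{defn}
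Let $M$ be a compact manifold. A compact set $X\subset\intr M$ is a \emph{pseudo-spine} of $M$ if $M-X\approx\partial M\times[0,1)$.
\end{defn}

This notion, which we take from \cite{AG96}, covers both of the usual meanings of \emph{spine}. If $M$ is PL and collapses to a polyhedron $X\subset \intr M$, then $X$ is a pseudo-spine by regular neighborhood theory \cite{RoSa}. The same is true if $M$ is the mapping cylinder of a map $\partial M\to X$.

Any two distinct interior points of a ball are disjoint spines. The first example to try after the ball is Mazur's compact contractible 4-manifold $Ma^4$. Its boundary is not simply connected \cite{Maz}, and it has a dunce hat spine \cite{Zee}. Two 2-complexes in a 4-manifold generally meet in finitely many points, and since the dunce hat is contractible no intersection number prevents us from removing them. Guilbault \cite{Gui19} posed the following two questions.

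\begin{ques}\label{q1}
Are there two disjoint dunce hat spines in $Ma^4$?
\end{ques}

\begin{ques}\label{q2}
Is there a compact contractible 4-manifold, not homeomorphic to $\mb{B}^4$, that has two disjoint spines?
\end{ques}

Our main theorem settles both.

\begin{thm}\label{main}
A compact contractible 4-manifold contains two disjoint pseudo-spines if and only if it is homeomorphic to $\mb{B}^4$.
\end{thm}

The plan has a parallel in Sparks's thesis \cite{Spa}. There, regular neighborhoods turn information about a spine into a decomposition of the manifold, and a sum of contractible manifolds is recognized from the boundary groups of its summands. The second step rests on projections, each of which kills one boundary group and keeps the others. These force any splitting into indecomposable free factors to match the given one. We'll see that the region $W$ between $\partial M$ and two disjoint spines carries projections of the same kind. Its group need not be a free product, so we work with direct sums of unitary representations in place of free products of groups.

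Two unitary representations of $\pi_1(\partial M)$, pulled back by the two projections and added, give a representation of $\pi_1(W)$. Among suitable representations with the same boundary values, it is the only one that splits. This makes it the only fixed point of a circle action on a compact space. On the other hand $\chi(W)=-1$, and this tends to give the space positive dimension. A closed manifold of positive dimension has no semifree circle action with exactly one fixed point.

Spaces of representations are seldom manifolds, and Chapter 2 supplies a substitute. In Chapter 3 we turn the outline above into an inequality. In Chapter 4 we find representations that violate the inequality whenever $\partial M$ is not simply connected.

\section{Elementary Results}

The next proposition contains everything we will use about the two spines.

\begin{prop}\label{W}
Let $M$ be a compact contractible 4-manifold with disjoint pseudo-spines $X_1$ and $X_2$, and let $\pi=\pi_1(\partial M)$. There is a compact connected orientable 4-manifold $W$ with the following properties, where $\{i,j\}=\{1,2\}$.
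\begin{enumerate}
\item $\partial W$ consists of three homology spheres $\Sigma_0=\partial M$, $\Sigma_1$, and $\Sigma_2$, and $\chi(W)=-1$.
\item There is a homomorphism $p_i:\pi_1(W)\to\pi$ which is the identity on $\pi_1(\Sigma_0)$ and an isomorphism on $\pi_1(\Sigma_i)$, and whose kernel is normally generated by the image of $\pi_1(\Sigma_j)$.
\item If $V$ is a local system pulled back by $p_i$, then $H^k(W;V)\to H^k(\Sigma_0;V)$ is an isomorphism for $k\le2$.
\end{enumerate}
\end{prop}

\begin{proof}
Identify $M-X_i$ with $\partial M\times[0,1)$ and let $N_i=X_i\cup(\partial M\times[t,1))$. These compact sets decrease to $X_i$ as $t\to1$, so we may fix $t$ with $N_1\cap N_2=\emptyset$. Since $M$ is $N_i$ with a collar attached, $N_i\approx M$. Put $\Sigma_i=\partial N_i$ and $W=M-\intr(N_1\cup N_2)$. The boundary of a compact contractible manifold is a homology sphere, and $\chi(W)=\chi(M)-\chi(N_1)-\chi(N_2)=-1$. This gives (1).

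The manifold $W\cup N_j$ is a product cobordism from $\Sigma_0$ to $\Sigma_i$. Let $p_i$ be induced by the inclusion of $W$ in it. Since $N_j$ is simply connected, (2) follows from Van Kampen's Theorem. Finally, for $k\le3$ we have
\[H^k(W\cup N_j,W;V)\cong H^k(N_j,\Sigma_j;V)\cong H_{4-k}(N_j;V)=0,\]
which gives (3).
\end{proof}

\section{History and Related Work}

The closest earlier result goes in the opposite direction from ours \cite{Gui95}.

\begin{thm}\emph{(Guilbault)}
For each $n\ge9$ there is a compact contractible $n$-manifold that is not a ball and contains two disjoint spines.
\end{thm}

Sanders later found examples for all $n\ge5$ \cite{San}. Spines are very flexible in those dimensions: Ancel and Guilbault showed that every compact contractible $n$-manifold with $n\ge5$ has a spine that is an arc \cite{AG95}. For $n\le3$ every compact contractible $n$-manifold is a ball. Thus dimension 4 was the only one in which the existence of examples was undecided.

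In dimension 4, recent work has concerned cutting a spine into collapsible pieces. Sparks \cite{Spa} did this for the spines of his Jester's manifolds, and Ancel and Sparks \cite{AnSp} showed that it cannot be done for the dunce hat.

\begin{note}
We borrow several ideas from other subjects. Drawing a contradiction from a lone reducible solution is an argument of Donaldson \cite{Don} and of Fintushel and Stern \cite{FiSt}. The principle that obstructions are isotropic, so that half of the equations can be discarded, underlies the work of Borisov and Joyce \cite{BoJo} and of Oh and Thomas \cite{OhTh} on Calabi--Yau 4-folds. The use of compact unitary groups and degree theory to solve equations in groups goes back to Gerstenhaber and Rothaus \cite{GeRo}. We prove the versions we need directly. They are finite dimensional and require no smooth structure on $W$.
\end{note}

\chapter{Flat Connections on a 4-Manifold}

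In this chapter $W$ is any compact connected oriented 4-manifold with nonempty boundary. Compact manifolds have the homotopy types of finite complexes \cite{Wes}. Using a mapping cylinder, we may therefore fix a finite simplicial pair $(K,L)$ homotopy equivalent to $(W,\partial W)$. Order the vertices of $K$. In formulas we label the vertices of a simplex $0,1,2,\dots$ in increasing order. Fix a 4-chain $\sum\kappa_\sigma\sigma$, with boundary in $L$, that represents the fundamental class.

\section{Connections and Cup Squares}

Let $V$ be a local system of Euclidean spaces of dimension $r$ on $K$, and write
\[h^k=\dim H^k(K,L;V),\qquad d^k=\dim H^k(L;V).\]
Note that $h^0=0$. The cup product gives a symmetric form on $H^2(K,L;V)$. Let $b^+$ and $b^-$ be its numbers of positive and negative eigenvalues, and define
\[I^\pm(V)=h^1-h^2+b^\pm.\]
Reversing the orientation of $W$ exchanges $I^+$ and $I^-$.

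\begin{lemma}\label{sum}
$I^+(V)+I^-(V)=d^0-d^1-r\chi(W)$.
\end{lemma}

\begin{proof}
By Poincar\'e--Lefschetz duality, $\dim H^k(K;V)=h^{4-k}$, and the radical of the form is the kernel of $H^2(K,L;V)\to H^2(K;V)$. The exact sequence of the pair, cut off at this kernel, gives
\[h^2-b^+-b^-=h^4-d^0+h^1-h^3+d^1.\]
Hence $I^++I^-=(h^1-h^2+h^3-h^4)+d^0-d^1$. The term in parentheses is $-r\chi(W,\partial W)=-r\chi(W)$.
\end{proof}

\begin{defn}
A \emph{connection} $a$ assigns a matrix $a_{01}\in U(m)$ to each oriented edge of $K$, with $a_{10}=a_{01}^{-1}$. For an edge path $c$, the \emph{holonomy} $a(c)$ is the product of these matrices from left to right. On each triangle put
\[P(012)=a_{01}a_{12}a_{02}^{-1},\qquad F=\tfrac12(P-P^{-1}).\]
We call $F=F(a)$ the \emph{curvature}, and we say $a$ is \emph{flat} if $P=1$ on every triangle. A \emph{gauge transformation} $g$ assigns an element of $U(m)$ to each vertex and acts by $(ga)_{01}=g_0a_{01}g_1^{-1}$. If $ga=a$ we call $g$ an \emph{automorphism} of $a$.
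\end{defn}

Let $\mf u(m)$ be the skew-Hermitian matrices, with inner product $-\tr(XY)$. Let $C^k$ be the Euclidean space of $\mf u(m)$-valued functions on the $k$-simplices of $K$ that vanish on $L$. A gauge transformation acts on $C^k$ by conjugating with its value at the first vertex of each simplex. For any connection $a$ define
\begin{align*}
(\delta_av)(0\dots k{+}1)&=a_{01}\,v(1\dots k{+}1)\,a_{01}^{-1}+\sum_{i\ge1}(-1)^iv(0\dots\hat\imath\dots k{+}1),\\
Q_a(v)&=-\sum_\sigma\kappa_\sigma\tr\big(v(012)\,a_{02}\,v(234)\,a_{02}^{-1}\big)\qquad(v\in C^2).
\end{align*}
Both formulas are compatible with gauge transformations. We will also apply $\delta_a$ to cochains that do not vanish on $L$.

When $a$ is flat, $\delta_a$ and $Q_a$ are the coboundary and the cup square for a local system $\Ad a$ with fiber $\mf u(m)$. Write $Z_a\subset C^2$ for the space of cocycles. Counting dimensions in the cochain complex gives
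\begin{equation}\label{count}
\codim Z_a+b^\pm=\dim C^2-\dim C^1+\dim C^0+I^\pm(\Ad a).
\end{equation}
The corresponding formula holds for each summand of $\Ad a$.

The \emph{velocity} of a path of connections is the 1-cochain $u=\dot aa^{-1}$. Differentiating the definition of $P$, we get
\begin{equation}\label{deriv}
\dot PP^{-1}=u(01)+a_{01}u(12)a_{01}^{-1}-Pu(02)P^{-1}.
\end{equation}
So at a flat connection the derivative of $P$, and also of $F$, is $\delta_au$. An infinitesimal gauge transformation $\eta$ moves $a$ with velocity $-\delta_a\eta$.

\section{The Leading Term of the Curvature}

Fix a flat connection on $L$, and let $\mc A$ be the set of all connections on $K$ that extend it. This is a product of unitary groups. Suppose $a(t)$, $0\le t<t_0$, is a real analytic arc in $\mc A$ which starts at a flat connection but is not flat for all $t$. Then
\[P=1+t^kv+O(t^{k+1})\]
for some $k\ge1$ and some nonzero $v\in C^2$, and $F=t^kv+O(t^{k+1})$. We call $v$ the \emph{leading term} of the arc.

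\begin{lemma}\label{isotropy}
The leading term satisfies $\delta_{a(0)}v=0$ and $Q_{a(0)}(v)=0$.
\end{lemma}

\begin{proof}
Write $P=1+t^kw(t)$, so that $w(0)=v$ and $w$ vanishes on $L$. Expand everything in power series and work over the ring $\mb C[t]/(t^k)$. Over this ring $a(t)$ is flat. It therefore defines a local system of matrix algebras, with a coboundary $\delta$, a cup product satisfying the Leibniz rule, and a trace.

On a tetrahedron, computing $a_{01}a_{12}a_{23}a_{03}^{-1}$ in two ways gives the exact identity
\[P(012)P(023)=a_{01}P(123)a_{01}^{-1}P(013).\]
Subtracting 1 and dividing by $t^k$, we find $\delta w\equiv0$ modulo $t^k$. In particular $\delta_{a(0)}v=0$.

Let $u$ be the velocity of the arc. By (\ref{deriv}), $\delta u\equiv kt^{k-1}v$ modulo $t^k$. Hence
\[\delta\tr(u\cup w)\equiv\tr(\delta u\cup w)\equiv kt^{k-1}\tr(v\cup v)\pmod{t^k},\]
where the last cup product is that of $a(0)$. The cochain $\tr(u\cup w)$ vanishes on $L$, so its coboundary is zero on the fundamental chain. Thus $kt^{k-1}Q_{a(0)}(v)\equiv0$ modulo $t^k$, and $Q_{a(0)}(v)=0$.
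\end{proof}

\section{Discarding Equations}

By Lemma \ref{isotropy}, a small curvature cannot point in an arbitrary direction. We'll use this to discard many of the equations $F=0$ without creating new solutions nearby. Write $\ind q$ for the number of negative eigenvalues of a quadratic form $q$.

\begin{lemma}\label{linear}
Let $Q$ be a quadratic form on a Euclidean space, and let $D$ be a linear map from it to another Euclidean space, with kernel $Z$. Then $\ind(Q-\lambda|D\cdot|^2)$ is nondecreasing in $\lambda$, and for large $\lambda$ it equals $\codim Z+\ind(Q|Z)$.
\end{lemma}

\begin{proof}
Monotonicity is clear. A negative definite subspace meets $Z$ in a subspace on which $Q$ is negative definite, which gives the upper bound. For the lower bound, add a complement of $Z$ to a maximal negative definite subspace of $Z$. On the unit sphere of this sum, $Q<0$ wherever $D=0$. By compactness $Q-\lambda|D\cdot|^2$ is negative on the whole sphere for large $\lambda$.
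\end{proof}

The next proposition also allows for extra linear relations $\ell$ among the equations.

\begin{prop}\label{discard}
Let $\mc G$ be a compact group of gauge transformations preserving $\mc A$. Let $\mc Y\subset\mc A$ be a closed, invariant, semialgebraic set, and let $\mc R$ be the set of flat connections in $\mc Y$. Let $H$ be a Euclidean space and let $\ell_a:C^2\to H$ be linear maps, polynomial in the entries of $a$ and their conjugates, with $\ell_{ga}(gv)=\ell_a(v)$ for $g\in\mc G$. Assume:
\begin{itemize}
\item[(A)] for $a\in\mc R$, $\ell_a$ maps the radical of $Q_a|Z_a$ onto $H$;
\item[(B)] $\ell_{a(0)}(v)=0$ whenever $v$ is the leading term of an analytic arc $a(t)$ in $\mc Y$.
\end{itemize}
Put $q_a(v)=Q_a(v)-\lambda(|\delta_av|^2+|\ell_av|^2)$. For every sufficiently large $\lambda$ there are an invariant open neighborhood $\mc O$ of $\mc R$ in $\mc A$ and a smooth invariant subbundle $\mc N\subset\mc O\times C^2$, of locally constant rank, such that
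\begin{enumerate}
\item for $a\in\mc R$, $\mc N_a$ is the sum of the negative eigenspaces of $q_a$;
\item if $a\in\mc O\cap\mc Y$ and $F(a)\in\mc N_a$, then $a$ is flat.
\end{enumerate}
\end{prop}

\begin{proof}
For $a\in\mc R$ let $\nu^\pm(a)=\codim Z_a+b^\pm(\Ad a)$. By Lemma \ref{linear},
\[\nu^\pm(a)=\max_\lambda\ \ind(\mp Q_a-\lambda|\delta_a\cdot|^2),\]
so both functions are lower semicontinuous. Since the connection on $L$ is fixed, their sum is constant by (\ref{count}) and Lemma \ref{sum}. Hence each of them is locally constant.

By (A), the subspace $Z_a\cap\ker\ell_a$ has codimension $\dim H$ in $Z_a$, and together with the radical it spans $Z_a$. So $Q_a$ has the same index on it as on $Z_a$. Lemma \ref{linear} now shows that $\ind q_a\le\nu^-(a)+\dim H$, with equality for large $\lambda$. The subsets of $\mc R$ on which equality holds are open and increase with $\lambda$. As $\mc R$ is compact, equality holds on all of $\mc R$ for large $\lambda$. Fix such a $\lambda$.

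Since $\ind q_a$ is locally constant on the compact set $\mc R$, there is an $\epsilon>0$ such that no $q_a$ with $a\in\mc R$ has an eigenvalue in $[-2\epsilon,0)$. Let $\mc O'$ be the set of $a\in\mc A$ for which $-\epsilon$ is not an eigenvalue of $q_a$ and $-1$ is not an eigenvalue of any $P(012)$. For $a\in\mc O'$ let $\mc N_a$ be the sum of the eigenspaces of $q_a$ with eigenvalue less than $-\epsilon$. This is a smooth invariant bundle satisfying (1). On $\mc O'$, a connection with $F=0$ is flat.

Consider the invariant semialgebraic set
\[\mc S=\{a\in\mc Y: F(a)\ne0\text{ and }q_a(F(a))\le-\epsilon|F(a)|^2\}.\]
Suppose its closure meets $\mc R$. By the Curve Selection Lemma \cite{BCR} there is an analytic arc with $a(0)\in\mc R$ and $a(t)\in\mc S$ for $t>0$. Its leading term satisfies $q_{a(0)}(v)\le-\epsilon|v|^2<0$. But $q_{a(0)}(v)=0$ by Lemma \ref{isotropy} and (B). So $\mc O=\mc O'-\overline{\mc S}$ contains $\mc R$, and it satisfies (2).
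\end{proof}

\section{Circle Actions with One Fixed Point}

\begin{lemma}\label{circle}
Let $S^1$ act smoothly on a manifold $\mc U$, and let $s$ be a smooth equivariant section of an equivariant vector bundle $\mc V$. Suppose that the zero set of $s$ is compact, and that the action on it is free except at a single fixed point $x$. Suppose also that
\[T_x\mc U=T\oplus\mb C^p\quad\text{and}\quad\mc V_x=T'\oplus\mb C^q,\]
where $S^1$ acts trivially on $T$ and $T'$ and by scalar multiplication on the other summands, and that $ds_x$ maps $T$ isomorphically onto $T'$. Then $p\le q$.
\end{lemma}

\begin{proof}
Suppose $k=p-q-1\ge0$. We may assume $\mc U$ is connected. Identify an invariant neighborhood of $x$ with a ball in $T\oplus\mb C^p$, and trivialize $\mc V$ equivariantly over it. Choose a complex linear surjection $B:\mb C^p\to\mb C^q$ and let $A(y,w)=(ds_xy,Bw)$. Replace $s$ by $(1-\psi)s+\psi A$, where $\psi$ is an invariant bump function equal to 1 near $x$. On $T$ the new section is $ds_xy+o(|y|)$, uniformly in $\psi$. So if $\psi$ has small support we have created no new fixed zeros. The zero set is still compact, and the action on it is still free away from $x$. Near $x$ it is now $\ker B\cong\mb C^{k+1}$, cut out transversely.

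Remove a small open ball about $x$. The remaining zeros form a compact subset of the open set on which the action is free. Divide that open set by $S^1$. Perturb the resulting section on a relatively compact neighborhood of its zeros, leaving it unchanged near the boundary of the ball, so that it is transverse to the zero section. Its zero set is then a compact manifold $Y$ with $\partial Y=\mb{CP}^k$, and $Y$ carries a circle bundle that restricts to the Hopf bundle on $\partial Y$. The $k$th power of the mod 2 Euler class of this bundle is a class on $Y$ that is nonzero on $[\partial Y]$. This is impossible.
\end{proof}

\chapter{Sums of Representations}

We now apply the previous chapter to the manifold $W$ of Proposition \ref{W}. There is one difficulty. If a representation of $\pi$ has nontrivial infinitesimal deformations, then prescribing it at both ends of a product cobordism is redundant, and the isomorphism required in Lemma \ref{circle} fails. We will locate this redundancy on a small subspace and remove it using the maps $\ell_a$.

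\section{Anchors}

Let $\pi$ be a group with a finite generating set $S$, and let $\alpha:\pi\to U(n)$ be a representation. A \emph{deformation} of $\alpha$ is a matrix valued function $\dot\alpha$ on $\pi$ such that
\[\dot\alpha(gh)=\dot\alpha(g)\alpha(h)+\alpha(g)\dot\alpha(h)\quad\text{and}\quad\dot\alpha(g)\alpha(g)^{-1}\in\mf u(n).\]
For a complex subspace $E\subset\mb C^n$ put $E^+=E+\sum_{\gamma\in S}\alpha(\gamma)E$.

\begin{defn}
We say $E$ \emph{anchors} $\alpha$ if every deformation with $\dot\alpha(\gamma)E=0$ for all $\gamma\in S$ has the form $\dot\alpha=\eta\alpha-\alpha\eta$, where $\eta\in\mf u(n)$ and $\eta E^+=0$.
\end{defn}

For example, the zero subspace anchors $\alpha$ exactly when $H^1(\pi;\Ad\alpha)=0$.

\begin{defn}
Let $\alpha,\beta:\pi\to U(n)$ both be anchored by $E$. The triple $(\alpha,\beta,E)$ is \emph{admissible} in either of the following cases:
\begin{itemize}
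\item[(a)] $\alpha=\beta$, and the identity is the only unitary matrix that commutes with $\alpha$ and fixes $E^+$ pointwise;
\item[(b)] $E=0$, and $\alpha$ and $\beta$ are nontrivial, irreducible, and inequivalent.
\end{itemize}
\end{defn}

The rest of the chapter is devoted to the following inequality.

\begin{thm}\label{inequality}
Let $M$ be a compact contractible 4-manifold with two disjoint pseudo-spines, and let $S$ be a finite generating set of $\pi=\pi_1(\partial M)$. There is a constant $J>0$ such that every admissible triple, of any dimension $n$, satisfies
\[n^2\le\dim H^1(\pi;\Hom(\beta,\alpha))+n\dim H^1(\pi;\alpha)+n\dim H^1(\pi;\beta)+Jn\dim E.\]
All dimensions here are complex.
\end{thm}

\section{The Equations}

Take $W$ from Proposition \ref{W} and $(K,L)$ as in Chapter 2. We keep the names $\Sigma_0,\Sigma_1,\Sigma_2$ for the components of $L$ and choose a vertex $x_k$ in each $\Sigma_k$. As before, $\{i,j\}=\{1,2\}$. Attaching discs to $K$ along arcs in their boundaries does not change the homotopy type. We may thus assume that there is an edge $\tau_i$ from $x_i$ to $x_0$, and that each edge of $L$ lies in a triangle whose third vertex is outside $L$. Then every edge path is homotopic, rel endpoints, to one with no edge in $L$.

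For $\gamma\in S$ choose an edge loop $\gamma_0$ in $\Sigma_0$ at $x_0$ representing $\gamma$, and an edge loop $\gamma_i$ in $\Sigma_i$ at $x_i$ with $p_i(\tau_i^{-1}\gamma_i\tau_i)=\gamma$. By the description of $\ker p_i$, there is a loop of the form
\begin{equation}\label{word}
\omega_{i,\gamma}=\gamma_i^{-1}\cdot\tau_i\gamma_0\tau_i^{-1}\cdot\prod_kc_k\sigma_kc_k^{-1}
\end{equation}
that is null-homotopic in $K$. Here each $\sigma_k$ is an edge loop in $\Sigma_j$ at $x_j$, and each $c_k$ is an edge path from $x_i$ to $x_j$ with no edge in $L$. Let $\mc P_i$ be the finite set of paths $c_k$ that occur as $\gamma$ ranges over $S$, and define
\[J=4(|S|+1)+2(|\mc P_1|+|\mc P_2|).\]
Observe that $J$ has been chosen before any representation.

Now let $(\alpha,\beta,E)$ be admissible, and write $\alpha_1=\alpha$ and $\alpha_2=\beta$. We use connections with $m=2n$. Write $\mb C^{2n}=V_1\oplus V_2$ with $V_i=\mb C^n$, and let $E_i\subset E_i^+\subset V_i$ be the copies of $E$ and $E^+$. Choose a flat $U(V_i)$-connection $\theta_i$ whose holonomy at $x_0$ is $\alpha_ip_i$. This holonomy is trivial on $\Sigma_j$, so we can take $\theta_i$ to be the identity on $\tau_i$ and on every edge of $\Sigma_j$. Then
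\[\theta_i(\gamma_i)=\theta_i(\gamma_0)=\alpha_i(\gamma).\]
Put $\theta=\theta_1\oplus\theta_2$. We have $\Ad\theta=\Ad\theta_1\oplus\Ad\theta_2\oplus\mf m$, where $\mf m\cong\Hom(\theta_2,\theta_1)$ is the off-diagonal part. Orient $W$ so that
\begin{equation}\label{orient}
I^-(\mf m)\ge I^+(\mf m).
\end{equation}

Let $\mc A$ be the manifold of connections that agree with $\theta$ on $L$. Let $\mc B\subset\mc A$ be the closed submanifold on which $a(\tau_i)$ fixes $E_i^+$ pointwise for $i=1,2$. Define
\[\varphi:\mc A\to\Phi=\bigoplus_{i=1,2}\ \bigoplus_{c\in\mc P_i}\Hom(E_i,V_j),\qquad\varphi(a)=\big(\pr_j\,a(c)^{-1}|E_i\big),\]
where $\pr_j$ is the projection to $V_j$. Put $\mc Y=\mc B\cap\varphi^{-1}(0)$ and let $\mc R$ be the set of flat connections in $\mc Y$. Every block diagonal connection in $\mc B$ lies in $\mc Y$, so $\theta\in\mc R$.

These conditions are designed to give
\begin{equation}\label{fixes}
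a(\omega_{i,\gamma})\xi=\xi\qquad\text{for all }a\in\mc Y\text{ and }\xi\in E_i,
\end{equation}
whether or not $a$ is flat. Indeed, $a(c_k)^{-1}\xi$ lies in $V_i$, where $a(\sigma_k)$ is the identity. So each factor $c_k\sigma_kc_k^{-1}$ of (\ref{word}) fixes $\xi$. Next $a(\tau_i\gamma_0\tau_i^{-1})\xi=\alpha_i(\gamma)\xi$, because $\xi$ and $\alpha_i(\gamma)\xi$ lie in $E_i^+$. Finally $a(\gamma_i)^{-1}$ returns this vector to $\xi$.

Let $\mc G_0$ be the compact group of gauge transformations $g$ such that
\begin{itemize}
\item $g$ is the identity on $\Sigma_0$, and
\item for $i=1,2$, $g|\Sigma_i$ is a block diagonal automorphism of $\theta|\Sigma_i$, and $g(x_i)$ fixes $E_i^+$ pointwise.
\end{itemize}
Since $K$ is connected and $g(x_0)=1$, this group acts freely on $\mc A$. Let $z\in S^1$ act by the constant gauge transformation $\hat z$ that equals $z$ on $V_1$ and 1 on $V_2$. The circle normalizes $\mc G_0$, and together they generate a compact group $\mc G$ preserving $\mc B$.

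In case (a), each $g\in\mc G_0$ is the identity on $V_i$ over $\Sigma_i$. In case (b), $\Phi=0$. Either way $\varphi$ is $\mc G_0$-invariant, and $\hat z$ multiplies each of its components by $z^{\pm1}$. So $\mc G$ preserves $\mc Y$.

It remains to define $\ell$. Since $\omega_{i,\gamma}$ is null-homotopic, it is freely equal, as a word in the edges, to a product $\prod_k\rho_k(\partial\Delta_k)^{\pm1}\rho_k^{-1}$. Here $\Delta_k$ is a triangle and $\rho_k$ is a path from $x_i$ to its first vertex. Using the same signs, set
\[\Lambda^{i,\gamma}_a(v)=\sum_k\pm\,a(\rho_k)\,v(\Delta_k)\,a(\rho_k)^{-1}.\]
For any smooth path $a_t$ of connections on $K$, not necessarily in $\mc A$, and any $l\ge1$,
\begin{equation}\label{Lambda}
P=1+t^lv+O(t^{l+1})\quad\Longrightarrow\quad a_t(\omega_{i,\gamma})=1+t^l\Lambda^{i,\gamma}_{a_0}(v)+O(t^{l+1}).
\end{equation}
Let $H_i\subset\Hom(E_i,V_i)^S$ be the real subspace consisting of the tuples
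\[\big(\alpha_i(\gamma)^{-1}\dot\alpha_i(\gamma)|E_i\big)_{\gamma\in S}\]
as $\dot\alpha_i$ ranges over the deformations of $\alpha_i$. Put $H=H_1\oplus H_2$. Define $\ell_a:C^2\to H$ by taking its $i$th component to be the orthogonal projection to $H_i$ of $(\pr_i\Lambda_a^{i,\gamma}(v)|E_i)_{\gamma\in S}$. A gauge transformation conjugates $\Lambda^{i,\gamma}$ by its value at $x_i$. So $\ell$ is $\mc G$-invariant in case (a), and it is zero in case (b).

We'll use the usual dictionary between cocycles and deformations. A $\mf u(V_i)$-valued 1-cocycle on $\Sigma_i$ determines a deformation of $\alpha_i$, namely the derivative of the holonomy at $x_i$. Every deformation arises in this way. The deformation is $\eta\alpha_i-\alpha_i\eta$ exactly when the cocycle is $-\delta\tilde\eta$ for a 0-cochain with $\tilde\eta(x_i)=\eta$.

\begin{lemma}\label{AB}
The maps $\ell_a$ satisfy hypotheses \emph{(A)} and \emph{(B)} of Proposition \ref{discard}.
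\end{lemma}

\begin{proof}
Hypothesis (B) is immediate from (\ref{fixes}) and (\ref{Lambda}).

For (A), let $a\in\mc R$ and let deformations $\dot\alpha_1$ and $\dot\alpha_2$ be given. Let $u$ be a 1-cochain on $K$ which on $\Sigma_i$ is a $\mf u(V_i)$-valued cocycle representing $\dot\alpha_i$, for $i=1,2$, and which is zero on all other edges. Then $\delta_au$ vanishes on $L$, so it lies in $Z_a$. Its class dies in $H^2(K;\Ad a)$, so it lies in the radical of $Q_a|Z_a$.

The connection $a_t=\exp(tu)a$ agrees with $a$ on $\Sigma_0$, on $\tau_i$, and on the paths $c_k$. On $\Sigma_j$ it is still the identity on $V_i$. The computation that proved (\ref{fixes}) therefore gives
\[a_t(\omega_{i,\gamma})\xi=a_t(\gamma_i)^{-1}\alpha_i(\gamma)\xi\qquad(\xi\in E_i).\]
Differentiating and using (\ref{Lambda}), we obtain $\Lambda_a^{i,\gamma}(\delta_au)\xi=-\alpha_i(\gamma)^{-1}\dot\alpha_i(\gamma)\xi$. Thus $\ell_a(\delta_au)$ can be any element of $H$.
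\end{proof}

Apply Proposition \ref{discard} to obtain $\mc O$ and $\mc N$. Let $\mc U=(\mc O\cap\mc B)/\mc G_0$, a smooth manifold with a circle action. The spaces $(C^2/\mc N_a)\oplus\Phi$ descend to an equivariant vector bundle $\mc V$ on $\mc U$, with an equivariant section
\[s(a)=\big(F(a)\bmod\mc N_a,\ \varphi(a)\big).\]
By Proposition \ref{discard}(2), the zero set of $s$ is the compact set $\mc R/\mc G_0$.

\section{The Fixed Point}

The class of $\theta$ is a zero of $s$ fixed by the circle. We check the hypotheses of Lemma \ref{circle} in two claims. The first is our counterpart of the uniqueness of free factors in \cite{Spa}.

\begin{claim}\label{unique}
The circle acts freely on $\mc R/\mc G_0-\{[\theta]\}$.
\end{claim}

\begin{proof}
Suppose $a\in\mc R$ and $g\hat za=a$, with $g\in\mc G_0$ and $z\ne1$. Then $g\hat z$ is an automorphism of $a$ that equals $\hat z$ on $\Sigma_0$. Its eigenspaces for $z$ and for 1 split $a$ into orthogonal flat subbundles $A_1$ and $A_2$ of rank $n$. Over $\Sigma_0$ we have $A_i=V_i$.

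We'll show that $A_i=V_i$ over $\Sigma_i$. In case (a), $g$ is the identity on $V_i$ there, so $V_i\subset A_i$, and the ranks agree. In case (b), $a|\Sigma_i$ is the sum of the nontrivial irreducible bundle $V_i$ and the trivial bundle $V_j$, so $A_i|\Sigma_i$ is one of these two. If it were trivial, the holonomy of $A_i$ would factor through $p_j$, and its values on $\Sigma_0$ would make it $\alpha_ip_j$. Then $\alpha_i$ would be a summand of $a|\Sigma_j$. This is impossible, since $a|\Sigma_j$ is the sum of $\alpha_j$ and a trivial bundle.

Taking orthogonal complements, we have $A_i=V_i$ over all of $L$. After a gauge transformation that is the identity on $L$, we may assume $a=a_1\oplus a_2$ is block diagonal. The holonomy of $a_i$ kills $\pi_1(\Sigma_j)$ and equals $\alpha_i$ on $\pi_1(\Sigma_0)$, so it is $\alpha_ip_i$. Hence $g_ia_i=\theta_i$ for a gauge transformation with $g_i(x_0)=1$.

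Since $a_i=\theta_i$ on $L$, the restriction $g_i|L$ is an automorphism, and it is the identity on $\Sigma_0$. Also $g_i(x_i)a_i(\tau_i)=\theta_i(\tau_i)=1$, so $g_i(x_i)$ fixes $E_i^+$ pointwise. Thus $g_1\oplus g_2\in\mc G_0$ and $[a]=[\theta]$.
\end{proof}

The tangent space of $\mc U$ at $[\theta]$ is
\begin{equation}\label{tangent}
\{u\in C^1:u(\tau_i)E_i^+=0\text{ for }i=1,2\}\,\big/\,\delta_\theta(\operatorname{Lie}\mc G_0).
\end{equation}
The circle fixes block diagonal cochains and acts on off-diagonal ones by scalar multiplication. The form $q_\theta$ is invariant, so it is the orthogonal sum of its diagonal and off-diagonal parts, and $\mc N_\theta$ splits accordingly. We take $\lambda$ large enough that the formula of Lemma \ref{linear} holds for each part.

\begin{claim}\label{fixed}
At $[\theta]$, the derivative of $s$ is an isomorphism between the subspaces fixed by the circle.
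\end{claim}

\begin{proof}
Write $\delta=\delta_\theta$. Let $T$ be the diagonal part of (\ref{tangent}), and let $Z'$ be the space of diagonal $v\in C^2$ with $\delta v=0$ and $\ell_\theta v=0$. Since block diagonal connections in $\mc B$ lie in $\mc Y$, formulas (\ref{fixes}) and (\ref{Lambda}) show that $\delta T\subset Z'$.

It suffices to prove that $\delta:T\to Z'$ is an isomorphism. For then $Z'$ consists of coboundaries, so $q_\theta$ vanishes on it. By Lemma \ref{linear}, the diagonal part of $\mc N_\theta$ is then a complement of $Z'$ among the diagonal cochains. The claim follows, as $\Phi$ has no nonzero fixed vector.

The $i$th component of $\ell_\theta$ depends only on the $i$th diagonal block, so we may treat the blocks separately. We treat the first, using coefficients in $\Ad\theta_1$.

\emph{Injectivity.} Let $u\in C^1$ be a cocycle with $u(\tau_1)E_1^+=0$. It vanishes on $\Sigma_0$, so by Proposition \ref{W}(3) we have $u=\delta\eta$ for a 0-cochain $\eta$ on $K$. The restriction of $\eta$ to $L$ is a cocycle. By the same proposition we may subtract a 0-cocycle on $K$ to make $\eta=0$ on $\Sigma_0$. The condition on $\tau_1$ then says that $\eta(x_1)E_1^+=0$. So $\eta\in\operatorname{Lie}\mc G_0$.

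\emph{Surjectivity.} Let $v\in Z'$. By Proposition \ref{W}(3), $v=\delta u$ for a 1-cochain $u$ on $K$, and $u|L$ is a cocycle. We adjust $u$ three times without changing $\delta u$.
\begin{itemize}
\item By Proposition \ref{W}(3), we can subtract a cocycle to make $u=0$ on $\Sigma_0$.
\item The coefficients are trivial on the homology sphere $\Sigma_2$. So we can subtract the coboundary of a 0-cochain supported there to make $u=0$ on $\Sigma_2$.
\item We can subtract the coboundary of a 0-cochain supported at $x_1$ to make $u(\tau_1)=0$.
\end{itemize}
Let $\dot\alpha$ be the deformation determined by $u|\Sigma_1$. The connection $\exp(tu)\theta_1$ has trivial holonomy along each $c_k\sigma_kc_k^{-1}$, and it has holonomy $\alpha(\gamma)$ along $\tau_1\gamma_0\tau_1^{-1}$. So (\ref{Lambda}) gives
\[\Lambda_\theta^{1,\gamma}(v)=-\alpha(\gamma)^{-1}\dot\alpha(\gamma).\]
The restrictions of these matrices to $E_1$ form an element of $H_1$. Hence $\ell_\theta v=0$ means that $\dot\alpha(\gamma)E=0$ for all $\gamma\in S$.

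Since $E$ anchors $\alpha$, we have $u|\Sigma_1=-\delta\tilde\eta$ for a 0-cochain $\tilde\eta$ on $\Sigma_1$ with $\tilde\eta(x_1)E_1^+=0$. Extend $\tilde\eta$ by zero. Then $u+\delta\tilde\eta$ vanishes on $L$, its value on $\tau_1$ kills $E_1^+$, and its coboundary is $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inequality}]
By Claims \ref{unique} and \ref{fixed}, Lemma \ref{circle} applies to $s$. We compute the real dimensions $2p$ and $2q$ of the summands that the circle moves. Let $c^k=\dim_{\mb R}C^k(K,L;\mf m)$, and continue to write $\dim E$ and $\dim E^+$ for complex dimensions.

The off-diagonal part of $\operatorname{Lie}\mc G_0$ is $C^0(K,L;\mf m)$, on which $\delta_\theta$ is injective. Each edge $\tau_i$ imposes $2n\dim E^+$ real conditions on off-diagonal cochains in (\ref{tangent}). Hence
\[2p=c^1-c^0-4n\dim E^+.\]
The map $\ell_\theta$ vanishes on off-diagonal cochains. By Lemma \ref{linear} and (\ref{count}), the off-diagonal part of $\mc N_\theta$ has dimension $c^2-c^1+c^0+I^-(\mf m)$. Hence
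\[2q=c^1-c^0-I^-(\mf m)+2n(|\mc P_1|+|\mc P_2|)\dim E.\]
Since $\dim E^+\le(|S|+1)\dim E$, the conclusion $p\le q$ yields
\[I^-(\mf m)\le Jn\dim E.\]

On the other hand, $\mf m$ has real rank $2n^2$ and $\chi(W)=-1$. By (\ref{orient}) and Lemma \ref{sum},
\[I^-(\mf m)\ge n^2-\dim_{\mb C}H^1(L;\mf m).\]
On $\Sigma_0$ the system $\mf m$ is $\Hom(\beta,\alpha)$. On $\Sigma_1$ it is a sum of $n$ copies of $\alpha$, and on $\Sigma_2$ it is a sum of $n$ copies of the complex conjugate of $\beta$. The first cohomology of a connected complex is that of its fundamental group, so the last two inequalities give the theorem.
\end{proof}

\chapter{Finite Covers of the Boundary}

To contradict Theorem \ref{inequality} we need representations whose cohomology and anchors are small compared with their dimension. Regular representations of large finite quotients will usually serve.

\section{Small Anchors}

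Let $\pi$ be generated by the finite set $S$, and let $\pi\to\Gamma$ be an epimorphism onto a group of order $n$, with kernel $\pi'$. Let $\alpha$ be the representation of $\pi$ on $\mb C[\Gamma]$ by left multiplication, with $\Gamma$ as an orthonormal basis. The Cayley graph of $\Gamma$ has an edge from $x$ to $\gamma x$ for each $x\in\Gamma$ and $\gamma\in S$. Its cycles represent classes in $H_1(\pi';\mb C)$, and they span this space.

\begin{lemma}\label{anchor}
Suppose $D\subset\Gamma$ spans a connected subgraph whose cycles span $H_1(\pi';\mb C)$, and suppose $D^{-1}D=\Gamma$. Then $(\alpha,\alpha,\mb C[D])$ is admissible.
\end{lemma}

\begin{proof}
Put $E=\mb C[D]$, so that $E^+=\mb C[D\cup SD]$. A matrix that commutes with $\alpha$ and fixes one basis vector fixes them all. So we need only show that $E$ anchors $\alpha$.

Let $\dot\alpha$ be a deformation with $\dot\alpha(\gamma)E=0$ for all $\gamma\in S$. For $g\in\pi$ and $x\in\Gamma$ write
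\[\dot\alpha(g)x=\sum_{y\in\Gamma}f_y(g,x)\,gxy.\]
The product rule becomes $f_y(gh,x)=f_y(g,hx)+f_y(h,x)$. Thus $g\mapsto f_y(g,1)$ is a homomorphism on $\pi'$. Its value on a cycle is the signed sum of the numbers $f_y(\gamma,x)$ along the edges. These numbers vanish for $x\in D$, so the homomorphism is zero. It follows that
\[f_y(g,x)=\eta_y(gx)-\eta_y(x)\]
for some function $\eta_y$ on $\Gamma$. By connectedness $\eta_y$ is constant on $D\cup SD$, and we normalize it to vanish there. Define $\eta x=\sum_y\eta_y(x)\,xy$. Then $\dot\alpha=\eta\alpha-\alpha\eta$ and $\eta E^+=0$.

It remains to see that $\eta$ is skew-Hermitian. Each $\eta-\alpha(g)\eta\alpha(g)^{-1}$ is skew-Hermitian, so $\eta+\eta^*$ commutes with $\alpha$. Its matrix entry $\langle(\eta+\eta^*)x,x'\rangle$ therefore depends only on $x^{-1}x'$. This entry vanishes for $x,x'\in D$, and $D^{-1}D=\Gamma$. Hence $\eta+\eta^*=0$.
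\end{proof}

Write $B(R)$ for the ball of radius $R$ about 1 in the Cayley graph, and $b_1(\pi')$ for $\dim H_1(\pi';\mb C)$. The ball of radius $R$ about $x$ is $B(R)x$.

\begin{lemma}\label{small}
For each integer $R\ge1$ there is a set $D$ as in Lemma \ref{anchor} with
\[|D|\le(4R+1)\Big(\frac n{|B(R)|}+b_1(\pi')\Big)+|B(2R)|.\]
\end{lemma}

\begin{proof}
Let $D_0$ be a maximal set of vertices at mutual distance greater than $2R$. Then $|D_0|\le n/|B(R)|$ and $B(2R)D_0=\Gamma$. Since the Cayley graph is connected, we can connect the points of $D_0$ using $|D_0|-1$ paths of length at most $4R+1$. This gives a connected subgraph whose vertex set $D_1$ has at most $(4R+1)|D_0|$ elements.

Extend a spanning tree of this subgraph to a spanning tree of the Cayley graph in which every vertex is within $2R$ of $D_1$. The cycles determined by the edges outside the tree span $H_1(\pi';\mb C)$, so some $b_1(\pi')$ of them do. Each has at most $4R$ vertices outside $D_1$.

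Let $D$ consist of $D_1$, the ball $B(2R)$, and the vertices of the tree paths joining the ends of the chosen edges to $D_1$. It spans a connected subgraph containing the chosen cycles, and it satisfies the stated bound. Finally $D^{-1}D\supset B(2R)D_0=\Gamma$.
\end{proof}

\section{Spines Must Meet}

We will use three known facts about the fundamental group $G$ of a closed orientable aspherical 3-manifold. The first two depend on Perelman's Geometrization Theorem \cite{MoTi}.

\begin{thm}\label{facts}
For such a group $G$ the following hold.
\begin{enumerate}
\item \emph{(Hempel \cite{Hem})} There is a nested sequence of finite index normal subgroups $G_k$ with trivial intersection.
\item \emph{(Lott--L\"uck \cite{LoLu}, L\"uck \cite{Luc})} The first $L^2$-Betti number of $G$ vanishes, and so $b_1(G_k)/[G:G_k]\to0$ for any such sequence.
\item For any finite generating set of $G$, the ratio $|B(R)|/R$ is unbounded.
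\end{enumerate}
\end{thm}

Statement (3) holds because a finitely generated group of at most linear growth is virtually cyclic \cite{WvD}, whereas $G$ and its finite index subgroups have cohomological dimension 3.

We can now prove the main theorem, which we repeat.

\medskip
\noindent\textbf{Theorem \ref{main}.} \emph{A compact contractible 4-manifold contains two disjoint pseudo-spines if and only if it is homeomorphic to $\mb{B}^4$.}

\begin{proof}
Two interior points of $\mb B^4$ are disjoint pseudo-spines. Conversely, suppose $M$ has two disjoint pseudo-spines, and suppose for contradiction that $\pi=\pi_1(\partial M)$ is nontrivial. Fix a finite generating set $S$, and let $J$ be given by Theorem \ref{inequality}.

Write $\partial M=\Sigma'\#\Sigma''$, where $\Sigma'$ is prime and $G=\pi_1(\Sigma')$ is nontrivial. Both summands are homology spheres, so $\Sigma'$ is irreducible. Let $\pi\to G$ be the projection that kills $\pi_1(\Sigma'')$. If $G'\subset G$ is a normal subgroup of finite index, its preimage $\pi'\subset\pi$ corresponds to a connected sum of a cover of $\Sigma'$ with copies of $\Sigma''$. Hence
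\begin{equation}\label{betti}
b_1(\pi')=b_1(G').
\end{equation}

\textbf{Case 1:} $G$ is finite. The only nontrivial finite fundamental group of a homology 3-sphere is the binary icosahedral group \cite{Ker}. This group has two inequivalent irreducible unitary representations of dimension 2. Pull them back to representations $\alpha$ and $\beta$ of $\pi$. Applying (\ref{betti}) with $G'=1$, and then the transfer, we see that $H^1(\pi;V)=0$ for every real or complex representation $V$ of $G$. So $(\alpha,\beta,0)$ is admissible, and Theorem \ref{inequality} gives $4\le0$.

\textbf{Case 2:} $G$ is infinite. Then $\Sigma'$ is aspherical by the Sphere Theorem. Give $G$ the generators coming from $S$. By Theorem \ref{facts}(3) we may choose $R$ so that, in $G$,
\[\frac{4R+1}{|B(R)|}<\frac1{2J}.\]
Let $G_k$ be as in Theorem \ref{facts}(1), and put $\Gamma_k=G/G_k$ and $n_k=|\Gamma_k|$. Then $n_k\to\infty$, and for large $k$ the balls of radius at most $2R$ have the same size in $\Gamma_k$ as in $G$. Take $D_k\subset\Gamma_k$ from Lemma \ref{small}. By (\ref{betti}) and Theorem \ref{facts}(2),
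\[\limsup_{k\to\infty}\frac{|D_k|}{n_k}<\frac1{2J}.\]

Let $\alpha$ be the representation of $\pi$ on $\mb C[\Gamma_k]$. By Shapiro's Lemma and (\ref{betti}), $\dim H^1(\pi;\alpha)=b_1(G_k)$. Also $\Hom(\alpha,\alpha)$ is a sum of $n_k$ copies of $\alpha$. Apply Theorem \ref{inequality} to the admissible triple $(\alpha,\alpha,\mb C[D_k])$ and divide by $n_k^2$. We obtain
\[1\le3\,\frac{b_1(G_k)}{n_k}+J\,\frac{|D_k|}{n_k},\]
which is false for large $k$.

Thus $\partial M$ is simply connected, and $\partial M\approx S^3$ by the Poincar\'e Conjecture \cite{MoTi}. Attaching a 4-ball to $M$ gives a homotopy 4-sphere, which is homeomorphic to $S^4$ by Freedman's theorem \cite{Fre}. The Generalized Schoenflies Theorem \cite{Bro} now shows that $M\approx\mb B^4$.
\end{proof}

This answers Question \ref{q2}. Question \ref{q1} is a special case, which we record along with the examples of \cite{Spa}.

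\begin{cor}
Any two spines of $Ma^4$ intersect. The same is true for every Jester's manifold whose boundary is not simply connected, and for every finite boundary connected sum of compact contractible 4-manifolds in which some summand is not homeomorphic to a ball.
\end{cor}

A homeomorphism of $M$ carries pseudo-spines to pseudo-spines, so we have also proved the following.

\begin{cor}
Let $M\not\approx\mb B^4$ be a compact contractible 4-manifold, and let $X$ be a pseudo-spine of $M$. Then $h(X)\cap X\ne\emptyset$ for every homeomorphism $h:M\to M$.
\end{cor}

\addcontentsline{toc}{chapter}{Bibliography}
\begin{thebibliography}{Gui95}

\bibitem[AG95]{AG95} F. D. Ancel and C. R. Guilbault, \emph{Compact contractible $n$-manifolds have arc spines $(n\ge5)$}, Pacific J. Math. 168 (1995).

\bibitem[AG96]{AG96} F. D. Ancel and C. R. Guilbault, \emph{Mapping swirls and pseudo-spines of compact 4-manifolds}, Topology Appl. 71 (1996).

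\bibitem[AnSp]{AnSp} F. Ancel and P. Sparks, \emph{Generalized dunce hats are not splittable}, arXiv:1803.00644.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem[BoJo]{BoJo} D. Borisov and D. Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on Calabi--Yau four-folds}, Geom. Topol. 21 (2017).

\bibitem[Bro]{Bro} M. Brown, \emph{A proof of the generalized Schoenflies theorem}, Bull. Amer. Math. Soc. 66 (1960).

\bibitem[Don]{Don} S. K. Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. 18 (1983).

\bibitem[FiSt]{FiSt} R. Fintushel and R. J. Stern, \emph{$SO(3)$-connections and the topology of 4-manifolds}, J. Differential Geom. 20 (1984).

\bibitem[Fre]{Fre} M. H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. 17 (1982).

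\bibitem[GeRo]{GeRo} M. Gerstenhaber and O. S. Rothaus, \emph{The solution of sets of equations in groups}, Proc. Nat. Acad. Sci. U.S.A. 48 (1962).

\bibitem[Gui95]{Gui95} C. R. Guilbault, \emph{Some compact contractible manifolds containing disjoint spines}, Topology 34 (1995).

\bibitem[Gui19]{Gui19} C. R. Guilbault, Questions 1 and 2, Problem Session of the 36th Workshop in Geometric Topology, University of Wisconsin--Milwaukee, June 1, 2019.

\bibitem[Hem]{Hem} J. Hempel, \emph{Residual finiteness for 3-manifolds}, in Combinatorial Group Theory and Topology, Ann. of Math. Stud. 111, Princeton University Press, 1987.

\bibitem[Ker]{Ker} M. A. Kervaire, \emph{Smooth homology spheres and their fundamental groups}, Trans. Amer. Math. Soc. 144 (1969).

\bibitem[LoLu]{LoLu} J. Lott and W. L\"uck, \emph{$L^2$-topological invariants of 3-manifolds}, Invent. Math. 120 (1995).

\bibitem[Luc]{Luc} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).

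\bibitem[Maz]{Maz} B. Mazur, \emph{A note on some contractible 4-manifolds}, Ann. of Math. (2) 73 (1961).

\bibitem[MoTi]{MoTi} J. Morgan and G. Tian, \emph{The Geometrization Conjecture}, Clay Mathematics Monographs 5, Amer. Math. Soc., 2014.

\bibitem[OhTh]{OhTh} J. Oh and R. P. Thomas, \emph{Counting sheaves on Calabi--Yau 4-folds, I}, Duke Math. J. 172 (2023).

\bibitem[RoSa]{RoSa} C. P. Rourke and B. J. Sanderson, \emph{Introduction to Piecewise-Linear Topology}, Springer, 1982.

\bibitem[San]{San} M. J. Sanders, \emph{Disjoint spines phenomena in certain contractible $n$-manifolds $(n\ge5)$}, Topology Appl. (2002).

\bibitem[Spa]{Spa} P. Sparks, \emph{Contractible $n$-Manifolds and the Double $n$-Space Property}, Ph.D. thesis, University of Wisconsin--Milwaukee, 2014, arXiv:1502.03154.

\bibitem[Wes]{Wes} J. E. West, \emph{Mapping Hilbert cube manifolds to ANR's: a solution of a conjecture of Borsuk}, Ann. of Math. (2) 106 (1977).

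\bibitem[WvD]{WvD} A. J. Wilkie and L. van den Dries, \emph{An effective bound for groups of linear growth}, Arch. Math. 42 (1984).

\bibitem[Zee]{Zee} E. C. Zeeman, \emph{On the dunce hat}, Topology 2 (1963).

\end{thebibliography}
\end{document}
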